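\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\Sep}{\mathrm{Sep}}
\newcommand{\dl}{\Delta_{\mathrm{LOCC}}}
\newcommand{\QMA}{\mathsf{QMA}}
\newcommand{\QMAL}{\mathsf{QMA}_{\mathrm{LOCC}}}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}

\title{Quantum de Finetti Theorems and Unentangled Proofs\\
for Unlimited Rounds of Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

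\begin{document}
\maketitle

\begin{abstract}
We study whether interaction helps separated parties to detect entanglement. In an LOCC protocol, each of $k$ parties holds a quantum system, and the parties take turns making local measurements and announcing the outcomes. Suppose that their systems are $k$ out of $n$ systems of dimension $d$ whose joint state is invariant under permutations. We show that there is a mixture of product states which no LOCC protocol distinguishes from their state with advantage more than $O(k\sqrt{\log d}/n^{1/4})$, whatever the number of rounds and the length of the messages. It follows that polynomially many unentangled quantum proofs, checked by an LOCC verifier, are no more powerful than one quantum proof: $\QMAL(k)=\QMA$. This settles a question of Aaronson, Beigi, Drucker, Fefferman and Shor. We also obtain a quasipolynomial-time separability test in the LOCC norm, and we show that quantum fingerprinting loses its exponential advantage when the referee is restricted to LOCC. Earlier de Finetti theorems with logarithmic dependence on the dimension applied only to one-way protocols. Our proof treats a distinguishing protocol as a generator of common randomness, and bounds what it can generate by introducing an eavesdropper.
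\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

\subsection{Problem Definition}

This work concerns two closely related questions, the \emph{de Finetti problem} in quantum information theory and the power of \emph{unentangled proofs} in complexity theory. In both we ask what can be gained from many rounds of classical communication.

Consider $k$ parties, each holding a finite-dimensional quantum system. In a protocol with \emph{local operations and classical communication} (LOCC), they speak in turns. The speaker performs a partial measurement on her own system, chosen in view of the earlier messages, and broadcasts the outcome. She keeps what remains of the system and may measure it again later. We write $\Pi(\rho)$ for the distribution of the transcript when the protocol $\Pi$ is run on the state $\rho$. Following \cite{MWW09}, the \emph{LOCC distance} between two states is
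\[
\dl(\rho,\sigma)=\sup_\Pi \Delta\bigl(\Pi(\rho),\Pi(\sigma)\bigr),
\]
where $\Delta$ is total variation distance. The supremum places no bound on rounds or on communication. A protocol is \emph{one-way} if each party speaks only once.

A state $\rho$ of $n$ systems of dimension $d$ is \emph{symmetric} if it is unchanged by every permutation of the systems. We write $\rho^{(k)}$ for its marginal on $k$ systems. The de Finetti problem asks how large $n$ must be to force $\rho^{(k)}$ to be close to a mixture of states of the form $\tau^{\otimes k}$. In computational applications $d$ is exponentially large, and so the question is whether $n=\mathrm{poly}(k,\log d)$ is enough.

In the class $\QMA(k)$, a polynomial-time quantum verifier receives $k$ proofs of polynomially many qubits each, promised to be in a product state. On yes-instances some such proofs are accepted with probability at least $c$. On no-instances all such proofs are accepted with probability at most $s$, where $c-s$ is at least inverse polynomial. The class $\QMA$ is $\QMA(1)$. The class $\QMAL(k)$ is obtained by requiring that the verifier's measurement can be carried out by an LOCC protocol among $k$ parties who hold one proof each. The question is whether $\QMAL(k)$ is larger than $\QMA$.

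\subsection{History}

In trace distance, $\rho^{(k)}$ is within $O(kd^2/n)$ of a mixture of product states \cite{CKMR07}. A polynomial dependence on $d$ is unavoidable there: the antisymmetric state of $n=d$ systems has a two-party marginal that is far from every separable state. So this theorem does not give an efficient way to replace several proofs by one.

Unentangled proofs were introduced by Kobayashi, Matsumoto and Yamakami \cite{KMY03}. Aaronson, Beigi, Drucker, Fefferman and Shor \cite{ABDFS09} asked about their power for LOCC verifiers. Brand\~ao, Christandl and Yard \cite{BCY11} proved a lower bound on the squashed entanglement of \cite{CW04}. From it they derived a de Finetti bound logarithmic in $d$, a quasipolynomial-time separability test, and the collapse of any constant number of proofs to one. These results were first stated for general LOCC, but an erratum \cite{BCY12} restricted them to one-way LOCC.

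The one-way theory has since been developed considerably. The entropy inequality was strengthened and given new proofs in \cite{LW14,BT24}. Brand\~ao and Harrow \cite{BH17} proved a multiparty de Finetti theorem by measuring some of the systems and conditioning on the outcomes, a method related to the rounding schemes of \cite{BRS11,RT12}. Li and Smith \cite{LS15} extended it to all one-way protocols, with error $O(k\sqrt{\log d/(n-k)})$, and concluded that polynomially many proofs with a one-way verifier give only $\QMA$. To our knowledge, the corresponding statements have remained open for protocols in which a party may speak twice, already for $k=2$.

There were reasons to think that interaction might change the answer. Harrow and Montanaro \cite{HM13} showed that verifiers whose acceptance operator is separable, a class that contains the LOCC verifiers, have the full power of $\QMA(k)$. In the classical setting, Bafna, Ghazi, Golowich and Sudan \cite{BGGS19} used pointer chasing to construct correlated inputs that look independent to every short protocol with few rounds, although a short protocol with more rounds detects the correlation.

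The same gap occurs in communication complexity. Suppose that Alice and Bob, who share no randomness, each send one message to a referee who must decide whether their $b$-bit inputs are equal. Classical messages must have $\Theta(\sqrt b)$ bits \cite{Amb96,NS96}, whereas $O(\log b)$ qubits suffice if the referee can measure the two messages jointly \cite{BCWW01}. Hasegawa, Kundu, Le Gall, Nishimura and Wang \cite{HKLNW25} asked whether such \emph{fingerprinting} is possible with an LOCC referee. They proved a lower bound of $\Omega(\sqrt b)$ for one-way referees, and a lower bound for a restricted class of two-way referees.

\subsection{Our Results}

Our main theorem says that $\mathrm{poly}(k,\log d)$ systems suffice against all LOCC protocols.

\begin{theorem}[de Finetti Theorem for LOCC]\label{thm:definetti}
Let $k\ge2$ and $n\ge 4k^2$, and let $\rho$ be a symmetric state on $(\C^d)^{\otimes n}$. There is a distribution $\nu$ over states on $\C^d$ such that
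\[
\dl\Bigl(\rho^{(k)},\ \E_{\tau\sim\nu}\,\tau^{\otimes k}\Bigr)\le \frac{k\sqrt{\ln d}}{n^{1/4}} .
\]
\end{theorem}

This answers the question about unentangled proofs in full.

\begin{theorem}[Unentangled Proofs with LOCC Verification]\label{thm:qma}
For every polynomial number of proofs $k\ge1$, we have $\QMAL(k)=\QMA$.
\end{theorem}

The next theorem collects the consequences for a bipartite state $\rho_{AB}$. Let $\Sep$ be the set of separable states, that is, mixtures of product states. We say that $\rho_{AB}$ is \emph{$N$-extendible} if it is the $AB_1$ marginal of a state on $AB_1\cdots B_N$ that is invariant under permutations of the $B_i$. Its \emph{squashed entanglement} $E_{\rm sq}(\rho)$ is the infimum of $\frac12I(A;B|E)$ over all finite-dimensional extensions $\rho_{ABE}$.

\begin{theorem}[Monogamy and Separability Testing]\label{thm:bipartite}
Let $d=\dim A\cdot\dim B\ge2$. For a state $\rho_{AB}$, let $\delta(\rho)=\min_{\sigma\in\Sep}\dl(\rho,\sigma)$.
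\begin{enumerate}
\item If $\rho$ is $N$-extendible, then $\delta(\rho)\le 5\sqrt{\ln d}/N^{1/6}$.
\item $E_{\rm sq}(\rho)=\Omega\bigl(\delta(\rho)^{14}/\ln^6 d\bigr)$.
\item For $0<\eps<1$, each of the following can be done in time $\exp(O(\eps^{-4}\ln^3 d))$ times a polynomial in the input length. Given $\rho$, distinguish $\rho\in\Sep$ from $\delta(\rho)\ge\eps$. Given the acceptance operator $T$ of an LOCC protocol, compute $\max_{\sigma\in\Sep}\tr T\sigma$ to within $\eps$.
\end{enumerate}
\end{theorem}

Finally, the exponential advantage of quantum fingerprints cannot be obtained by any LOCC referee.

\begin{theorem}[No Fingerprinting with an LOCC Referee]\label{thm:finger}
Suppose that on inputs $x,y\in\{0,1\}^b$, Alice and Bob send $q$-qubit states $\alpha_x$ and $\beta_y$, possibly mixed. Suppose that some two-party LOCC protocol, run on $\alpha_x\otimes\beta_y$, decides whether $x=y$ with error at most $1/3$ for all $x,y$. Then $q=\Omega(b^{1/3})$.
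\end{theorem}

Our exponents are weaker than those known for one-way protocols, and we do not know whether they are optimal. Also, the one-way analogue of Theorem~\ref{thm:bipartite}(2) has no dependence on $d$ at all \cite{BCY11,BCY12}. For general LOCC we reduce the dependence from polynomial to polylogarithmic, but we do not remove it.

\subsection{Brief Overview of Construction and Proofs}

Our starting point is an idea from \cite{BGGS19}. To show that certain protocols cannot generate common randomness from a source, that paper shows that they cannot distinguish the source from the product of its marginals (see Proposition~3.3 there). It then follows the correlated inputs one message at a time, keeping track of the conditional independence that survives each message.

A de Finetti theorem is an indistinguishability statement of the same kind, so we use this connection in the opposite direction. We show that a protocol which distinguishes a state from the product of its marginals must generate common randomness, and then we rule out the common randomness. We measure the latter by the \emph{yield} of the protocol, which is the total information that the listeners' systems hold about the messages as they arrive. For two classical parties, this is the expression for the key rate in \cite{LCV17}, and Hadar, Liu, Polyanskiy and Shayevitz \cite[Theorem~4]{HLPS19} showed that it bounds the divergence between the two transcript distributions. We prove the same bound for any number of quantum parties.

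As the number of rounds is unlimited, we cannot bound the yield by round elimination. Instead we introduce an eavesdropper who holds a quantum system $E$. Common randomness is either secret from her or known to her. For two parties $A$ and $B$, the secret part is at most $I(A;B|E)$, by the argument that bounds secret key rates \cite{Mau93,AC93,CW04}. The known part is at most $I(M;E)$, where $M$ is the transcript. Together these give
\begin{equation}\label{eq:intro}
D\bigl(\Pi(\rho_{AB})\,\big\|\,\Pi(\rho_A\otimes\rho_B)\bigr)\ \le\ I(A;B|E)+I(M;E).
\end{equation}
Auxiliary eavesdroppers are used in a similar way in the secret key bound of Gohari and Anantharam \cite{GA10}. What matters in \eqref{eq:intro} is that the last term involves only the transcript, which is classical.

In a symmetric state both terms can be made small at once. We give the eavesdropper about $\sqrt n$ of the spare systems, and the chain rule bounds the first term by $O(\log d/\sqrt n)$. We then run $\Pi$ on about $n$ further pairs of systems and condition on the transcripts, in the manner of \cite{BH17}. The eavesdropper has only $O(\sqrt n\log d)$ qubits, so one more transcript says little about her, and the second term is also $O(\log d/\sqrt n)$. The product states in our mixture are the products of marginals after this conditioning. The eavesdropper's systems are never measured and appear only in the analysis.

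\paragraph{Organization of Rest of the Paper.}
Section~\ref{sec:constr} constructs the mixture of product states for a given protocol. Section~\ref{sec:reduction} states the claim that this mixture fools the protocol, and gives the reductions through which the claim is applied. Section~\ref{sec:eve} states our main technical theorem, the $k$-party form of \eqref{eq:intro}, and derives Theorems~\ref{thm:definetti}--\ref{thm:finger} from it. Section~\ref{sec:proofs} proves the technical theorem.

\section{Construction}\label{sec:constr}

We first fix notation. All systems are finite-dimensional, and entropies are measured in nats. For states we write $\Delta(\rho,\sigma)=\frac12\|\rho-\sigma\|_1$ and $D(\rho\|\sigma)=\tr\rho(\ln\rho-\ln\sigma)$. Distributions are treated as diagonal states. Note that $\dl\le\Delta$ and that $\dl$ obeys the triangle inequality. We write $H$ for von Neumann entropy, $H(X|V)=H(XV)-H(V)$, and $I(X;Y|V)=H(X|V)-H(X|YV)$. The \emph{total correlation} of $A_1,\dots,A_k$ given $E$ is
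\begin{equation}\label{eq:cor}
\Cor(A_1,\dots,A_k|E)=\sum_{i=1}^kH(A_i|E)-H(A_1\cdots A_k|E)
=\sum_{i=2}^k I(A_1\cdots A_{i-1};A_i|E).
\end{equation}
We use the following standard facts; see \cite{Wil17}.
\begin{itemize}
\item \emph{Chain rule:} $I(X;YW|V)=I(X;W|V)+I(X;Y|WV)$.
\item \emph{Strong subadditivity:} $I(X;Y|V)\ge0$.
\item \emph{Data processing:} $D$ and $\Delta$ do not increase when the same channel is applied to both states, and $I(X;Y|V)$ does not increase under a channel applied to $X$ or to $Y$.
\item \emph{Classical systems:} if $Z$ is classical, then conditioning on $Z$ amounts to averaging over its values. Moreover $I(X;Y|Z)\le2\ln\dim X$ and $I(X;Z)\le\ln\dim X$.
\item \emph{Pinsker's inequality:} $\Delta(\rho,\sigma)\le\sqrt{D(\rho\|\sigma)/2}$.
\end{itemize}

\begin{definition}[Protocols]\label{def:protocol}
A \emph{protocol} $\Pi$ on systems $A_1,\dots,A_k$ has a finite number $r$ of rounds and a speaker $s(t)\in\{1,\dots,k\}$ for each round $t$. For each sequence $v$ of $t-1$ earlier messages, it specifies a finite family $\{\Lambda_{v,u}\}_u$ of completely positive maps on $A_{s(t)}$ whose sum is trace preserving. In round $t$ the speaker applies this instrument and broadcasts the outcome $u$ as the message $M_t$. The transcript is $M=(M_1,\dots,M_r)$.
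\end{definition}

An instrument may change the dimension of the speaker's system. We embed the possible outputs of a round in a common space and keep the name $A_i$ for it. Fixing the order of the speakers loses no generality, since messages may be empty. Shared randomness is also covered, since a party can toss coins and announce them.

If some set of transcripts is declared accepting, then the acceptance probability on $\rho$ equals $\tr T\rho$ for an operator $T$, called the \emph{acceptance operator}. Let $\mathcal T$ be the closure of the set of all acceptance operators. It is compact, and it is convex because of shared randomness. By the definition of total variation distance,
\begin{equation}\label{eq:dual}
\dl(\rho,\sigma)=\max_{T\in\mathcal T}\tr T(\rho-\sigma).
\end{equation}
In particular, bounds on $\dl$ apply also to limits of protocols with more and more rounds.

We now describe the mixture that will fool a given protocol.

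\begin{definition}[The Mixture $\sigma_{\rho,\Pi}$]\label{def:mixture}
Let $k\ge2$ and $n\ge4k^2$. Let $\rho$ be a symmetric state of systems $C_1,\dots,C_n$ of dimension $d$, and let $\Pi$ be a protocol on $k$ such systems. Put $L=\lceil\sqrt n\rceil$ and $J=\lceil n/(2k)\rceil$. Choose $J$ disjoint ordered \emph{blocks} of $k$ systems each, with block $J$ equal to $(C_1,\dots,C_k)$, and $L$ further systems $F_1,\dots,F_L$. Let $M^i$ denote the transcript obtained by running $\Pi$ on block $i$, and let $Z_j=(M^1,\dots,M^j)$.
\begin{itemize}
\item Draw $j$ uniformly from $\{0,\dots,J-1\}$, run $\Pi$ on blocks $1,\dots,j$, and let $Z=(j,Z_j)$.
\item Let $\rho_z$ be the state of the unmeasured systems given $Z=z$, and let $\tau_z$ be its marginal on $C_1$.
\item Let $\sigma_{\rho,\Pi}=\E_Z\,\tau_Z^{\otimes k}$.
\end{itemize}
\end{definition}

There are enough systems for this. Indeed $\sqrt n\ge2k\ge4$, so $kJ+L\le n/2+k+\sqrt n+1\le n/2+2\sqrt n\le n$.

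A permutation of the unmeasured systems commutes with the measurement, so each $\rho_z$ is symmetric. In particular, all its one-system marginals equal $\tau_z$. Since block $J$ is not measured, we also have $\E_Z\,\rho_Z^{(k)}=\rho^{(k)}$.

The systems $F_i$ are reserved for the eavesdropper. We write $E_\ell=F_1\cdots F_\ell$, with $E_0$ trivial. The next lemma shows that, on average, she accounts for nearly all the correlation in block $J$ and yet knows almost nothing about its transcript.

\begin{lemma}\label{lem:average}
Let $j\in\{0,\dots,J-1\}$ and $\ell\in\{0,\dots,L-1\}$ be uniform and independent. Then
\[
\E_{j,\ell}\,\Cor(C_1,\dots,C_k|E_\ell Z_j)\le\frac{k(k-1)\ln d}{\sqrt n}
\qquad\text{and}\qquad
\E_{j,\ell}\,I(M^J;E_\ell|Z_j)\le\frac{k\ln d}{\sqrt n}.
\]
The first quantity is evaluated before $\Pi$ is run on block $J$, and the second afterwards.
\end{lemma}

\begin{proof}
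Fix $j$ and $2\le i\le k$, and write $C_{<i}=C_1\cdots C_{i-1}$. Given $Z_j$, the state is invariant under exchanging $C_i$ with $F_{\ell+1}$. By this and the chain rule,
\[
\sum_{\ell=0}^{L-1}I(C_{<i};C_i|E_\ell Z_j)
=\sum_{\ell=0}^{L-1}I(C_{<i};F_{\ell+1}|E_\ell Z_j)
=I(C_{<i};E_L|Z_j)\le2(i-1)\ln d .
\]
Summing over $i$ as in \eqref{eq:cor} and dividing by $L\ge\sqrt n$ gives the first bound.

Now fix $\ell$. The state $\rho$ is invariant under exchanging block $J$ with block $j+1$, and this exchange does not move $E_\ell$ or blocks $1,\dots,j$. Hence
\[
\sum_{j=0}^{J-1}I(M^J;E_\ell|Z_j)
=\sum_{j=0}^{J-1}I(M^{j+1};E_\ell|Z_j)
=I(Z_J;E_\ell)\le\ell\ln d .
\]
The average of $\ell$ is $(L-1)/2\le\sqrt n/2$, and $J\ge n/(2k)$. This gives the second bound.
\end{proof}

\section{Related Indistinguishability Problems}\label{sec:reduction}

Our theorems differ in what they assume about the state, and in whether one protocol or all protocols must be fooled. In this section we state a single indistinguishability claim and give the reductions that lead to it. The proof of the claim is left to the later sections.

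\subsection{The Main Indistinguishability Claim}

\begin{lemma}\label{lem:main}
In the setting of Definition~\ref{def:mixture},
\[
\Delta\bigl(\Pi(\rho^{(k)}),\Pi(\sigma_{\rho,\Pi})\bigr)\le\frac{k\sqrt{\ln d}}{n^{1/4}}.
\]
\end{lemma}

\subsection{Reduction to a Single Protocol}

The mixture in Lemma~\ref{lem:main} depends on $\Pi$. A standard minimax argument, used also in the one-way case \cite{BH17,LS15}, removes this dependence.

\begin{proposition}\label{prop:minimax}
Let $\omega$ be a $k$-party state and let $\mathcal S$ be a compact convex set of states on the same systems. Suppose that for each protocol $\Pi$ there is $\sigma\in\mathcal S$ with $\Delta(\Pi(\omega),\Pi(\sigma))\le\eps$. Then there is $\sigma\in\mathcal S$ with $\dl(\omega,\sigma)\le\eps$.
\end{proposition}

\begin{proof}
By hypothesis, $\min_{\sigma\in\mathcal S}\tr T(\omega-\sigma)\le\eps$ for every acceptance operator $T$. By continuity this holds for all $T\in\mathcal T$. The function $\tr T(\omega-\sigma)$ is affine in each argument, and both $\mathcal S$ and $\mathcal T$ are compact and convex. So \eqref{eq:dual} and the minimax theorem give
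\[
\min_{\sigma\in\mathcal S}\dl(\omega,\sigma)
=\max_{T\in\mathcal T}\min_{\sigma\in\mathcal S}\tr T(\omega-\sigma)\le\eps .\qedhere
\]
\end{proof}

\subsection{Reduction to Symmetric States}

Our construction needs spare copies of every party's system, while an extendible state supplies copies of $B$ only. We produce the missing copies of $A$ with the following theorem of Fawzi and Renner. It is used only for parts (1) and (2) of Theorem~\ref{thm:bipartite}.

\begin{theorem}[\cite{FR15}]\label{thm:fr}
For every state $\rho_{XYV}$ there is a channel $\mathcal R$ from $V$ to $XV$ such that the state $\rho'=(\mathrm{id}_Y\otimes\mathcal R)(\rho_{YV})$ satisfies $\|\sqrt{\rho}\sqrt{\rho'}\|_1\ge e^{-I(X;Y|V)/2}$.
\end{theorem}

By the Fuchs--van de Graaf inequality, this implies $\Delta(\rho,\rho')\le\sqrt{1-e^{-I(X;Y|V)}}\le\sqrt{I(X;Y|V)}$.

\begin{proposition}\label{prop:twosided}
Let $\rho_{AB}$ be $N$-extendible, and let $n\ge2$ and $g\ge1$ be integers with $ng\le N$. There is a symmetric state $\omega$ of $n$ systems $C_i=A_iB_i$ such that
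\[
\Delta(\omega_{A_1B_2},\rho_{AB})\le\sqrt{2\ln(\dim A)/g}.
\]
\end{proposition}

\begin{proof}
Let $\hat\rho$ be the extension on $AB_1\cdots B_N$. By the chain rule,
\[
\sum_{\ell=0}^{g-1}I(A;B_{\ell+1}|B_1\cdots B_\ell)\le2\ln\dim A,
\]
so the term for some $\ell<g$ is at most $2\ln(\dim A)/g$. Apply Theorem~\ref{thm:fr} with $X=A$, $Y=B_{\ell+1}$ and $V=B_1\cdots B_\ell$, and discard $V$ from the output. This gives a channel $\mathcal R$ from $\ell$ copies of $B$ to $A$ such that
\[
\rho'=(\mathcal R\otimes\mathrm{id})(\hat\rho_{B_1\cdots B_{\ell+1}})
\quad\text{satisfies}\quad
\Delta(\rho',\rho_{AB})\le\sqrt{2\ln(\dim A)/g}.
\]
From $\hat\rho$ take $n$ disjoint groups of $\ell+1$ copies of $B$, and discard everything else. In group $i$, apply $\mathcal R$ to the first $\ell$ copies, call the output $A_i$, and rename the last copy $B_i$. The resulting state $\omega$ is symmetric, because $\hat\rho$ is invariant under permuting the groups. Any $\ell+1$ distinct copies of $B$ have the same marginal under $\hat\rho$, so $\omega_{A_1B_2}=\rho'$.
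\end{proof}

The last reduction is due to Li and Winter \cite{LW18}. We include its short proof.

\begin{proposition}[\cite{LW18}]\label{prop:lw}
For every state $\rho_{ABE}$ and every $N\ge1$, there is an $N$-extendible state within trace distance $N\sqrt{I(A;B|E)}$ of $\rho_{AB}$.
\end{proposition}

\begin{proof}
Let $\eta=\sqrt{I(A;B|E)}$. Theorem~\ref{thm:fr} gives a channel from $E$ to $BE$ that takes $\rho_{AE}$ to within $\eta$ of $\rho_{ABE}$. Starting from $\rho_{AE}$, apply it $N$ times to produce $B_1,\dots,B_N$. By induction, using data processing and the triangle inequality, the state of $AB_iE$ just after the $i$th application is within $i\eta$ of $\rho_{ABE}$. Later applications do not change the marginal on $AB_i$. Discarding $E$ and permuting the $B_i$ uniformly at random gives the required extension.
\end{proof}

\section{The Eavesdropper Inequality}\label{sec:eve}

Our main technical theorem bounds the ability of any protocol to distinguish a state from the product of its marginals. It requires no symmetry, and it involves neither the dimensions nor the number of rounds.

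\begin{theorem}\label{thm:tech}
Let $\omega$ be a state on $A_1\cdots A_kE$, and let $\Pi$ be a protocol on $A_1,\dots,A_k$ with transcript $M$. Then
\[
D\bigl(\Pi(\omega_{A_1\cdots A_k})\,\big\|\,\Pi(\omega_{A_1}\otimes\cdots\otimes\omega_{A_k})\bigr)
\ \le\ \Cor(A_1,\dots,A_k|E)+(k-1)\,I(M;E).
\]
The first term on the right is evaluated in $\omega$, and the second after $\Pi$ has been run on $\omega$.
\end{theorem}

The inequality can be tight. If all the parties and $E$ hold the same uniform bit and every party announces it, then both sides equal $(k-1)\ln2$.

We prove Theorem~\ref{thm:tech} in Section~\ref{sec:proofs}. Here we assume it and deduce everything else.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
For each value $z$ of $Z$ and each $\ell<L$, apply Theorem~\ref{thm:tech} to $\rho_z$, with $A_i=C_i$ and $E=E_\ell$. The product of the marginals is $\tau_z^{\otimes k}$, and the left side does not depend on $\ell$. Averaging over $z$ and $\ell$ and using Lemma~\ref{lem:average}, we get
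\begin{align*}
\E_Z\,D\bigl(\Pi(\rho_Z^{(k)})\,\big\|\,\Pi(\tau_Z^{\otimes k})\bigr)
&\le\E_{j,\ell}\Bigl[\Cor(C_1,\dots,C_k|E_\ell Z_j)+(k-1)\,I(M^J;E_\ell|Z_j)\Bigr]\\
&\le\frac{2k(k-1)\ln d}{\sqrt n}.
\end{align*}
Recall that $\rho^{(k)}=\E_Z\,\rho_Z^{(k)}$ and that $\Pi(\cdot)$ is linear. By convexity of $\Delta$, Pinsker's inequality and concavity of the square root,
\[
\Delta\bigl(\Pi(\rho^{(k)}),\Pi(\sigma_{\rho,\Pi})\bigr)
\le\E_Z\,\Delta\bigl(\Pi(\rho_Z^{(k)}),\Pi(\tau_Z^{\otimes k})\bigr)
\le\sqrt{\frac{k(k-1)\ln d}{\sqrt n}} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:definetti}]
Let $\mathcal S$ be the convex hull of the states $\tau^{\otimes k}$. It is compact and contains every $\sigma_{\rho,\Pi}$. Now combine Lemma~\ref{lem:main} with Proposition~\ref{prop:minimax}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qma}]
We have $\QMA\subseteq\QMAL(k)$, since the first party can run a $\QMA$ verifier alone. For the converse we may assume $k\ge2$. Let $V$ be an LOCC verifier for $k$ proofs of $q$ qubits each, with completeness $c$ and soundness $s$, and let $p$ be a polynomial with $c-s\ge1/p$. Put $d=2^{kq}$ and $n=(3kp)^4(kq)^2$. Then $n$ is polynomial, $n\ge4k^2$, and $k\sqrt{\ln d}/n^{1/4}\le1/(3p)$.

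The new verifier receives a single proof made of $n$ systems, each consisting of $k$ registers of $q$ qubits. It picks a uniformly random sequence of $k$ distinct systems, takes the $i$th register of the $i$th system in the sequence, and runs $V$ on these $k$ registers.

On a yes-instance, let $\psi_1,\dots,\psi_k$ be proofs that $V$ accepts with probability at least $c$. The new verifier accepts $(\psi_1\otimes\cdots\otimes\psi_k)^{\otimes n}$ with the same probability.

On a no-instance, take any proof and let $\rho$ be its average over all permutations of the $n$ systems. The chosen systems are in the state $\rho^{(k)}$. Discarding the unused registers and running $V$ is an LOCC protocol on these $k$ systems. On any state $\tau^{\otimes k}$ it accepts with probability at most $s$, because $V$ then receives a product state. By Theorem~\ref{thm:definetti}, it accepts $\rho^{(k)}$ with probability at most $s+1/(3p)$.

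The random sequence can be sampled in polynomial time with exponentially small error. So an inverse polynomial gap remains, and the usual amplification for $\QMA$ completes the proof.
\end{proof}

For the bipartite results we use the following form of Theorem~\ref{thm:definetti}.

\begin{corollary}\label{cor:pairs}
Let $\omega$ be a symmetric state of $n\ge16$ systems $C_i=A_iB_i$, each of dimension $d$. Then $\delta(\omega_{A_1B_2})\le2\sqrt{\ln d}/n^{1/4}$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:definetti} with $k=2$, and let the two parties discard $B_1$ and $A_2$ respectively. This does not increase $\dl$, and it turns $\E\,\tau^{\otimes2}$ into the separable state $\E\,\tau_A\otimes\tau_B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bipartite}]
(1) The bound exceeds $1$ when $N\le4^6$, so assume $N>4^6$. Apply Proposition~\ref{prop:twosided} with $g=\lfloor N^{1/3}\rfloor\ge N^{1/3}/2$ and $n=\lfloor N^{2/3}\rfloor\ge N^{2/3}/2\ge16$. Together with Corollary~\ref{cor:pairs}, it gives
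\[
\delta(\rho)\le\sqrt{\frac{2\ln d}{g}}+\frac{2\sqrt{\ln d}}{n^{1/4}}
\le\bigl(2+2^{5/4}\bigr)\frac{\sqrt{\ln d}}{N^{1/6}}\le\frac{5\sqrt{\ln d}}{N^{1/6}}.
\]

(2) Let $\delta=\delta(\rho)$, which we may assume is positive, and let $N=\lceil(10\sqrt{\ln d}/\delta)^6\rceil=O(\delta^{-6}\ln^3d)$. For any extension $\rho_{ABE}$, Proposition~\ref{prop:lw} and part (1) give $\delta\le N\sqrt{I(A;B|E)}+\delta/2$. Hence $I(A;B|E)\ge\delta^2/(4N^2)=\Omega(\delta^{14}/\ln^6d)$.

(3) We use a symmetric extension relaxation in the style of \cite{DPS04}. Let $n=\lceil(4/\eps)^4\ln^2d\rceil\ge16$, and let $\mathcal K$ be the set of marginals $\omega_{A_1B_2}$ of symmetric states of $n$ systems $A_iB_i$. The set $\mathcal K$ is convex, and it contains every product state $\alpha\otimes\beta$, as witnessed by $(\alpha\otimes\beta)^{\otimes n}$. So $\Sep\subseteq\mathcal K$. By Corollary~\ref{cor:pairs}, every $\kappa\in\mathcal K$ has $\delta(\kappa)\le\eps/2$.

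It follows that $\min_{\kappa\in\mathcal K}\Delta(\rho,\kappa)$ is $0$ if $\rho\in\Sep$, and is at least $\eps/2$ if $\delta(\rho)\ge\eps$. By \eqref{eq:dual}, it also follows that
\[
\max_{\sigma\in\Sep}\tr T\sigma\ \le\ \max_{\kappa\in\mathcal K}\tr T\kappa\ \le\ \max_{\sigma\in\Sep}\tr T\sigma+\eps/2 .
\]
Both optimizations over $\mathcal K$ are semidefinite programs of size $d^{O(n)}=\exp(O(\eps^{-4}\ln^3d))$, and it suffices to solve them to accuracy $\eps/5$.
\end{proof}

The lower bound for fingerprinting uses one more feature of the construction: the label $Z$ of the product state comes from measuring only $n$ systems.

\begin{proof}[Proof of Theorem~\ref{thm:finger}]
Clearly $q\ge1$. Let $d=4^q$ and $n=12^4(2q)^2$, so that $2\sqrt{\ln d}/n^{1/4}\le1/6$. Draw $X$ uniformly from $\{0,1\}^b$ and prepare $n$ systems $C_i=A_iB_i$ in the state $(\alpha_X\otimes\beta_X)^{\otimes n}$. The average of this state over $X$ is a symmetric state $\rho$. Let $\Pi$ be the protocol on $C_1,C_2$ that runs the referee on $A_1$ and $B_2$. It accepts $\rho^{(2)}$ with probability at least $2/3$. By Lemma~\ref{lem:main}, it accepts $\sigma_{\rho,\Pi}$ with probability at least $1/2$.

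Given $X$, the systems are in a product state, so $\tau_z=\E[\alpha_X\otimes\beta_X\mid Z=z]$. Let $X'$ be a fresh sample from the conditional distribution of $X$ given $Z$. Then the $A_1B_2$ marginal of $\sigma_{\rho,\Pi}$ is $\E[\alpha_X\otimes\beta_{X'}]$, which the referee accepts with probability at most $1/3+\Pr[X'=X]$. Therefore $\Pr[X'=X]\ge1/6$.

On the other hand, $X'$ is the outcome of a measurement $\{G_x\}$ on $2qn$ qubits. As in \cite{Nay99},
\[
\Pr[X'=X]=2^{-b}\sum_x\tr\bigl[G_x(\alpha_x\otimes\beta_x)^{\otimes n}\bigr]\le2^{-b}\sum_x\tr G_x=2^{2qn-b}.
\]
So $2qn\ge b-\log_26$. Since $n=O(q^2)$, we conclude that $q=\Omega(b^{1/3})$.
\end{proof}

\section{Proof of Theorem~\ref{thm:tech}}\label{sec:proofs}

Throughout this section, fix the state $\omega$ on $A_1\cdots A_kE$ and the $r$-round protocol $\Pi$. We write $M_{\le t}=(M_1,\dots,M_t)$ and $M_{<t}=M_{\le t-1}$. Let $\omega^t$ be the joint state of $M_{\le t}A_1\cdots A_kE$ after $t$ rounds, so that $\omega^0=\omega$.

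\subsection{Preliminaries: Two Facts about Local Operations}

\begin{fact}\label{fact:nosignal}
Round $t$ does not change the joint state of $M_{<t}$, $E$ and the systems $A_i$ with $i\ne s(t)$.
\end{fact}

\begin{proof}
For each value $v$ of $M_{<t}$, the map $\sum_u\Lambda_{v,u}$ is trace preserving and acts only on $A_{s(t)}$.
\end{proof}

The second fact is familiar from the theory of multiparty squashed entanglement \cite{YHH09}.

\begin{fact}\label{fact:cor}
$\Cor(A_1,\dots,A_k|E)$ is nonnegative, and it does not increase when a channel is applied to one of the $A_i$.
\end{fact}

\begin{proof}
Nonnegativity follows from the last expression in \eqref{eq:cor} and strong subadditivity. The middle expression is symmetric in the parties, so we may assume that the channel acts on $A_k$. In the last expression, only the term $I(A_1\cdots A_{k-1};A_k|E)$ is then affected, and it does not increase by data processing.
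\end{proof}

\subsection{A Reformulation in Terms of Common Randomness}

\begin{definition}[Yield]\label{def:yield}
The \emph{yield} of $\Pi$ on $\omega$ is
\[
Y=\sum_{t=1}^r\ \sum_{i\ne s(t)}I(M_t;A_i|M_{<t})_{\omega^t}.
\]
\end{definition}

Each term is evaluated at the moment when $M_t$ is sent, before the listener $i$ disturbs her system again. Informally, it counts the part of the message that the listener could have obtained from her own system, and hence the randomness that she comes to share with the speaker at no cost in communication. The theorem splits into two statements about this quantity. The first says that distinguishing requires common randomness.

\begin{lemma}\label{lem:dist}
$D\bigl(\Pi(\omega_{A_1\cdots A_k})\,\big\|\,\Pi(\omega_{A_1}\otimes\cdots\otimes\omega_{A_k})\bigr)\le Y$.
\end{lemma}

The second divides the common randomness into a part that is secret from $E$ and a part that is known to $E$.

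\begin{lemma}\label{lem:secret}
$Y\le\Cor(A_1,\dots,A_k|E)_\omega+(k-1)\,I(M;E)_{\omega^r}$.
\end{lemma}

Theorem~\ref{thm:tech} follows at once from these two lemmas, which we prove in turn.

\subsection{From Distinguishing to Common Randomness: Proof of Lemma~\ref{lem:dist}}

We compare the real execution with $k$ hybrid experiments. In the $i$th, only party $i$ is real, and the others are imitated by a classical process that sees nothing but the transcript.

\begin{proof}[Proof of Lemma~\ref{lem:dist}]
Let $P=\Pi(\omega_{A_1\cdots A_k})$ and $Q=\Pi(\omega_{A_1}\otimes\cdots\otimes\omega_{A_k})$. Write $P(u|v)$ for the probability under $P$ that the next message is $u$, given the prefix $v$. If $P(v)=0$, let $P(\cdot|v)$ be an arbitrary distribution.

For a transcript $m$, let $a_i(m)$ be the trace of the operator obtained from $\omega_{A_i}$ by applying, in order, the maps $\Lambda_{m_{<t},m_t}$ with $s(t)=i$. Let $p_i(m)=\prod_{t:\,s(t)=i}P(m_t|m_{<t})$. Then
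\begin{equation}\label{eq:factor}
P(m)=\prod_{i=1}^kp_i(m)\qquad\text{and}\qquad Q(m)=\prod_{i=1}^ka_i(m).
\end{equation}

\paragraph{The hybrids.}
Fix $i$. In hybrid $i$, party $i$ starts with the state $\omega_{A_i}$ and follows the protocol. Whenever another party should speak after a prefix $v$, the message is drawn from $P(\cdot|v)$ using fresh randomness. The transcript of this experiment has the distribution
\begin{equation}\label{eq:hybrid}
P_i(m)=a_i(m)\prod_{i'\ne i}p_{i'}(m).
\end{equation}
Let $\theta^t$ be the state of $M_{\le t}A_i$ after $t$ rounds of hybrid $i$, and let
\[
D_t=D\bigl(\omega^t_{M_{\le t}A_i}\,\big\|\,\theta^t\bigr).
\]
We have $D_0=0$. We now bound $D_t$ in terms of $D_{t-1}$, which also shows by induction that every $D_t$ is finite.

\paragraph{Case 1: $s(t)=i$.}
In both experiments the same channel is applied to $M_{<t}A_i$. By data processing, $D_t\le D_{t-1}$.

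\paragraph{Case 2: $s(t)\ne i$.}
In the real execution, let $\xi_v$ be the normalized state of $A_i$ after the prefix $v$, and let $\xi_{vu}$ be its normalized state after $v$ is followed by $u$. By Fact~\ref{fact:nosignal},
\begin{equation}\label{eq:avg}
\xi_v=\sum_uP(u|v)\,\xi_{vu}.
\end{equation}
Write $\theta^{t-1}=\sum_v\proj{v}\otimes\theta_v$, where the $\theta_v$ are unnormalized. After round $t$ the two states are
\[
\omega^t_{M_{\le t}A_i}=\sum_{v,u}\proj{v,u}\otimes P(v)P(u|v)\,\xi_{vu}
\qquad\text{and}\qquad
\theta^t=\sum_{v,u}\proj{v,u}\otimes P(u|v)\,\theta_v .
\]
The sums below range over prefixes of positive probability under $P$. For these, the support of $\xi_{vu}$ lies in that of $\xi_v$ by \eqref{eq:avg}, and the support of $\xi_v$ lies in that of $\theta_v$ because $D_{t-1}$ is finite. The terms $\ln P(u|v)$ cancel in $D_t$, so
\begin{align*}
D_t&=\sum_{v,u}P(v)P(u|v)\bigl[\ln P(v)-H(\xi_{vu})-\tr\xi_{vu}\ln\theta_v\bigr],\\
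D_{t-1}&=\sum_vP(v)\bigl[\ln P(v)-H(\xi_v)-\tr\xi_v\ln\theta_v\bigr].
\end{align*}
By \eqref{eq:avg}, the terms containing $\ln\theta_v$ have the same sum in both lines. Therefore
\[
D_t-D_{t-1}=\sum_vP(v)\Bigl[H(\xi_v)-\sum_uP(u|v)H(\xi_{vu})\Bigr]=I(M_t;A_i|M_{<t})_{\omega^t}.
\]

\paragraph{Combining the hybrids.}
Summing over the rounds and then discarding $A_i$, we obtain
\begin{equation}\label{eq:onehybrid}
D(P\|P_i)\le D_r\le\sum_{t:\,s(t)\ne i}I(M_t;A_i|M_{<t})_{\omega^t}.
\end{equation}
In particular, $P(m)>0$ implies $P_i(m)>0$, and so $a_i(m)>0$, for every $i$. For such $m$, equations \eqref{eq:factor} and \eqref{eq:hybrid} give
\[
\frac{P(m)}{Q(m)}=\prod_{i=1}^k\frac{p_i(m)}{a_i(m)}=\prod_{i=1}^k\frac{P(m)}{P_i(m)} .
\]
Taking logarithms and averaging over $m\sim P$ shows that $D(P\|Q)=\sum_iD(P\|P_i)$. By \eqref{eq:onehybrid}, this is at most $Y$.
\end{proof}

\subsection{Bounding the Common Randomness: Proof of Lemma~\ref{lem:secret}}

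We track the correlation that remains among the parties given everything the eavesdropper has seen. Each round uses up at least as much of it as the secret randomness that the round produces.

\begin{proof}[Proof of Lemma~\ref{lem:secret}]
Let $\Phi_t=\Cor(A_1,\dots,A_k|EM_{\le t})_{\omega^t}$. Fix a round $t$ and write $s=s(t)$. For each value of $M_{<t}$, the speaker's instrument is a channel from $A_s$ to $A_sM_t$. Apply Fact~\ref{fact:cor} to this channel, counting $M_t$ as part of the speaker's system, and average over $M_{<t}$. With all entropies evaluated in $\omega^t$, we get
\begin{align*}
\Phi_{t-1}
&\ge\sum_{i\ne s}H(A_i|EM_{<t})+H(A_sM_t|EM_{<t})-H(A_1\cdots A_kM_t|EM_{<t})\\
&=\sum_{i\ne s}H(A_i|EM_{<t})+H(A_s|EM_{\le t})-H(A_1\cdots A_k|EM_{\le t})\\
&=\Phi_t+\sum_{i\ne s}I(M_t;A_i|EM_{<t}).
\end{align*}
The second line subtracts $H(M_t|EM_{<t})$ from each of the last two entropies. Since $\Phi_r\ge0$, summing over the rounds gives
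\begin{equation}\label{eq:secretpart}
\sum_{t=1}^r\ \sum_{i\ne s(t)}I(M_t;A_i|EM_{<t})_{\omega^t}\le\Phi_0=\Cor(A_1,\dots,A_k|E)_\omega .
\end{equation}

Next, by Fact~\ref{fact:nosignal}, the state of $M_{\le t}E$ does not change after round $t$. The chain rule therefore gives
\begin{equation}\label{eq:knownpart}
\sum_{t=1}^rI(M_t;E|M_{<t})_{\omega^t}=I(M;E)_{\omega^r}.
\end{equation}

Finally, by strong subadditivity and the chain rule, in the state $\omega^t$ we have
\[
I(M_t;A_i|M_{<t})\le I(M_t;A_iE|M_{<t})=I(M_t;A_i|EM_{<t})+I(M_t;E|M_{<t}).
\]
Sum this over all $t$ and over the $k-1$ listeners $i\ne s(t)$. The left side sums to $Y$. By \eqref{eq:secretpart} and \eqref{eq:knownpart}, the right side sums to at most $\Cor(A_1,\dots,A_k|E)_\omega+(k-1)\,I(M;E)_{\omega^r}$. This proves the lemma, and with it Theorem~\ref{thm:tech}.
\end{proof}

\end{document}
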